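\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\vol}{vol}
\title{\bfseries Moishezon structures on \(\CP^n\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}
\begin{abstract}
Projective space can carry exotic complex structures, and conjecturally none of them is Moishezon. In every dimension we prove that a Moishezon manifold homeomorphic to \(\CP^n\) is rationally connected, and that it is biholomorphic to \(\CP^n\) exactly when its tangent bundle is semistable. General type is excluded by a form of Yau's uniformization theorem that needs neither a K\"ahler metric nor a nef canonical bundle. A counterexample to the conjecture would have a foliation of rank at least three and codimension at least two whose degree exceeds its rank. For \(n\ge5\) we do not exclude such foliations.
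\end{abstract}

\section{The Moishezon case}\label{sec:main}
\begin{theorem}\label{thm:main}
Let \(X\) be a compact complex manifold that is bimeromorphic to a compact K\"ahler manifold and homeomorphic to \(\CP^n\), \(n\ge2\). Then \(X\) is Moishezon and rationally connected, its Picard group is generated by a big line bundle \(L\), and \(K_X=L^{-(n+1)}\). Moreover, the following are equivalent.
\begin{enumerate}
\item[\rm(i)] \(X\) is biholomorphic to \(\CP^n\).
\item[\rm(ii)] The tangent bundle \(T_X\) is semistable.
\item[\rm(iii)] \(H^0(X,\Omega_X^p\otimes L^j)=0\) for \(2\le p\le n-3\) and \(1\le j\le p\).
\item[\rm(iv)] \(X\) contains a smooth rational curve with normal bundle \(\OO(1)^{\oplus(n-1)}\).
\item[\rm(v)] The linear system \(|L|\) maps \(X\) onto a variety of dimension at least \(n-2\).
\end{enumerate}
\end{theorem}

The degree of a torsion-free sheaf \(G\) is defined by \(\det G=L^{\deg G}\). Semistability refers to the slope \(\deg G/\operatorname{rank}G\).

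Hirzebruch--Kodaira \cite{HK} and Yau \cite{Yau} showed that a K\"ahler manifold homeomorphic to \(\CP^n\) is the standard one. Some hypothesis is needed. The complex six-spheres of Alp\"oge and Claude \cite{Alpoge,Engel} give exotic structures on \(\CP^3\), and Liu, Xia and Xu \cite{LXX} obtained exotic structures on \(\CP^6\) from their Hilbert squares. None of these is Moishezon. The assertion that no Moishezon example exists is Conjecture \(\mathrm{MP}_n\) in Nakamura \cite{Nak91}. It is a theorem for \(n=3\), by Koll\'ar \cite{Kollar} and Nakamura \cite{Nak87}; see also Peternell \cite{Pet}. The difficulty is that \(L\) may be negative on some curves, so Kodaira vanishing and Mori theory are unavailable.

The auxiliary bundles we use are well known. The Higgs bundle \(\OO\oplus T_X\) is Simpson's \cite{Sim88}. The extension of \(T_X\) by \(\OO\) was studied by Tian \cite{Tian}, and Greb, Kebekus and Peternell \cite{GKP22} used it to uniformize projective varieties with nef anticanonical class. Iwai, Jinnouchi and Zhang \cite{IJZ} prove Miyaoka--Yau inequalities for projective varieties with big canonical or anticanonical class. Jinnouchi \cite{Jin} describes the anticanonical model in the K-stable case of equality. Here \(X\) need not be projective, its anticanonical ring is not assumed finitely generated, and the conclusion concerns \(X\) itself. We have not found Theorem~\ref{thm:main} in the literature.

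Section~\ref{sec:survey} reviews the earlier results and states those we use. We determine the possible first Chern classes below, and complete the proof in Sections~\ref{sec:ball}--\ref{sec:foliation}.

\subsection{The big generator and the first Chern class}\label{sec:generator}
Let \(X\) be as in Theorem~\ref{thm:main}. Hodge decomposition and Hodge symmetry hold on \(X\). Every Betti number is at most one, so \(h^{p,q}=0\) for \(p\ne q\). A K\"ahler modification
\[
 \pi:X'\longrightarrow X
\]
has \(h^{2,0}=0\) and is therefore projective. Thus \(X\) is Moishezon. The manifold \(X'\) is simply connected, since \(X\) is.

The exponential sequence gives \(\operatorname{Pic}X=H^2(X;\mathbb Z)=\mathbb Z\). The image of a very ample divisor of \(X'\) is big, so one generator \(L\) is big. In particular every nonzero effective divisor has positive degree. Put \(x=c_1(L)\), \(c_1(X)=cx\) and \(\epsilon=\int_Xx^n=\pm1\).

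Invariance of \(w_2\) gives \(c\equiv n+1\pmod 2\). By Novikov's theorem the rational Pontryagin classes are those of \(\CP^n\). The Riemann--Roch calculation of Hirzebruch and Kodaira, in the form of \cite[\S2.3]{LXX}, gives
\[
 1=\chi(X,\OO_X)=\epsilon\binom{t}{n},\qquad t=\frac{c+n-1}{2}.
\]
For an integer \(t\), this binomial coefficient is \(\pm1\) only when \(t=n\) or \(t=-1\). Hence
\begin{equation}\label{eq:cases}
 K_X=L^{-(n+1)}\ \text{ and }\ \epsilon=1,
 \qquad\text{or}\qquad K_X=L^{n+1}.
\end{equation}
In both cases \(c_1^2-2c_2=p_1=(n+1)x^2\), so
\begin{equation}\label{eq:MY}
 2(n+1)c_2(X)=n\,c_1(X)^2\qquad\text{in }H^4(X;\mathbb Q).
\end{equation}

\textbf{Further results.} Two steps of the proof apply beyond projective space. Every compact complex manifold of general type and dimension \(n\ge2\) satisfying \eqref{eq:MY} is a ball quotient (Theorem~\ref{thm:ball}). On a simply connected Moishezon manifold with Picard group \(\mathbb Z\), every semistable bundle with \(c_1=c_2=0\) is trivial (Theorem~\ref{thm:flat}).

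\textbf{Scope.} This paper falls short of the full conjecture. Condition (iii) is vacuous for \(n\le4\), but we cannot verify it for \(n\ge5\). Theorem~\ref{thm:foliation} describes the case that remains.

\section{Rigidity of projective space}\label{sec:survey}
The table concerns a compact complex manifold homeomorphic to \(\CP^n\).

\medskip
\noindent
\begin{tabular}{@{}p{.29\linewidth}@{\hspace{.03\linewidth}}p{.67\linewidth}@{}}
\hline
\textbf{Hypothesis}&\textbf{Conclusion}\\ \hline
K\"ahler&Standard for all \(n\) \cite{HK,Yau}.\\
Smooth limit of \(\CP^n\)&Standard for all \(n\) \cite{Siu}.\\
Moishezon, \(n=3\)&Standard \cite{Kollar,Nak87}.\\
Moishezon, many sections&Standard if \(K_X=L^{-(n+1)}\), \(h^0(L)\ge n+1\), and \(n-1\) general members of \(|L|\) meet outside the base locus \cite{Nak91}.\\
Moishezon&Rationally connected for all \(n\), and standard under any condition of Theorem~\ref{thm:main}.\\
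None&Exotic examples exist for \(n=3\) and \(n=6\) \cite{LXX}.\\ \hline
\end{tabular}

\subsection{Results used in the proofs}\label{sec:tools}
Let \(Y\) be a smooth complex projective variety of dimension \(n\ge2\).

\smallskip
\textbf{(A) Simpson's theorems.} Fix an ample class \(H\). A stable Higgs bundle \((E,\theta)\) of rank \(r\) with \((2rc_2-(r-1)c_1^2)H^{n-2}=0\) has a Hermitian metric whose connection \(\nabla+\theta+\theta^*\) is projectively flat. Here \(\nabla\) is the Chern connection. For a system of Hodge bundles the summands are orthogonal \cite[Theorem~1, Proposition~3.4 and \S8]{Sim88}. If \(Y\) is simply connected, an \(H\)-semistable vector bundle with \(c_1H^{n-1}=\operatorname{ch}_2H^{n-2}=0\) is trivial \cite[Corollary~3.10]{Sim92}.

\textbf{(B) Canonical models.} If \(Y\) is of general type, it has a canonical model \(W\) \cite{BCHM}. The tangent sheaf of \(W\) is semistable with respect to \(K_W\) \cite{Gue}.

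\textbf{(C) Bogomolov's theorems.} Let \(H_1,\dots,H_{n-1}\) be ample. A torsion-free sheaf of rank \(r\) that is semistable for \(H_1\cdots H_{n-1}\) satisfies
\((c_1^2-2r\operatorname{ch}_2)H_2\cdots H_{n-1}\ge0\) \cite[Theorem~3.2]{Langer}. For \(p<n\), the bundle \(\Omega^p_Y\) contains no big invertible subsheaf \cite{Bog}.

\textbf{(D) Volumes.} Nef \(\mathbb Q\)-divisors \(P,Q\) satisfy \(\vol(P-Q)\ge P^n-nP^{n-1}Q\). Given a big divisor \(L\) and \(\varepsilon>0\), there is a smooth projective modification on which \(L\equiv H+N\), where \(H\) is an ample \(\mathbb Q\)-divisor, \(N\) is effective, and \(H^n\ge\vol(L)-\varepsilon\). These results are due to Siu and Fujita \cite[\S2.2 and Theorem~11.4.4]{Laz}.

\textbf{(E) Movable classes.} Let \(\alpha\) be a nonzero movable curve class. Harder--Narasimhan filtrations exist for the \(\alpha\)-slope, and reflexive tensor products of semistable sheaves are semistable \cite{GKP16}. If all nonzero torsion-free quotients of a foliation have positive \(\alpha\)-degree, then its leaves are algebraic and the closure of a general leaf is rationally connected \cite[Theorem~1.1]{CP}.

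\textbf{(F) Normalization.} Let \(Z\) be a complex variety with normalization \(\nu:\widetilde Z\to Z\), and let \(M\) be a line bundle on \(Z\). Every homomorphism \(\Omega_Z^r\to M\) extends uniquely to \(\Omega^r_{\widetilde Z}\to\nu^*M\) \cite[Proposition~4.5]{ADK}. By uniqueness the statement is \'etale local, so it holds for algebraic spaces. Moishezon spaces are algebraic spaces \cite{Artin}.

\smallskip
We usually write a divisor and its pullbacks with the same letter.

\section{Uniformization in general type}\label{sec:ball}
\begin{theorem}\label{thm:ball}
Let \(X\) be a connected compact complex manifold of dimension \(n\ge2\) with big canonical bundle. If \eqref{eq:MY} holds, then the universal cover of \(X\) is the unit ball.
\end{theorem}

\begin{proof}
The manifold \(X\) is Moishezon. Choose a projective modification \(\pi:X'\to X\) that admits a morphism \(\varphi:X'\to W\) to the canonical model. Put \(H=\varphi^*K_W\), and write
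\[
 K_{X'}=H+N=\pi^*K_X+R.
\]
Here \(N\) is effective and \(\varphi\)-exceptional. The divisor \(R\) is effective, and its components are exactly the \(\pi\)-exceptional divisors. For sufficiently divisible \(m\), the fixed part of \(|mK_{X'}|\) equals \(mN\) and contains \(mR\). Thus \(\varphi\) contracts every \(\pi\)-exceptional divisor.

It follows that \(\pi^*T_X\) and \(T_W\) agree over the complement of a subset of codimension at least two in \(W\). Divisors contracted by \(\varphi\) have degree zero against \(H^{n-1}\). By (B), every nonzero subsheaf of \(\pi^*T_X\) therefore has \(H\)-slope at most \(-H^n/n\).

\textbf{A stable Higgs bundle on \(X'\).} Let \(E=\OO_{X'}\oplus\pi^*T_X\). Define \(\theta\) to be zero on the second summand, and to be
\[
 d\pi:\OO_{X'}\longrightarrow\pi^*T_X\otimes\Omega^1_{X'}
\]
on the first. An invariant subsheaf with nonzero projection to \(\OO_{X'}\) generically contains \(\pi^*T_X\), and so has full rank. Hence every invariant subsheaf \(G\) of rank \(1\le k\le n\) lies in \(\pi^*T_X\), and
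\begin{equation}\label{eq:gap}
 \mu_H(G)\le-\frac{H^n}{n}<-\frac{H^n}{n+1}=\mu_H(E).
\end{equation}

Choose an ample divisor \(A\) such that \(E\) embeds in a direct sum of copies of \(\OO(A)\). Then \(kA-c_1(G)\) is effective. The numbers \(c_1(G)H^{n-1-i}A^i\) are thus bounded above independently of \(G\). The gap in \eqref{eq:gap} is also independent of \(G\). So \((E,\theta)\) is stable for the ample class \(H+\delta A\) when \(\delta>0\) is small and rational.

\textbf{The period map.} The discriminant of \(E\) vanishes by \eqref{eq:MY}. By (A) we obtain a projectively flat connection \(\nabla+\theta+\theta^*\). It preserves the Hermitian form of signature \((1,n)\) obtained by reversing the sign of the metric on \(\pi^*T_X\). The first summand is a positive line, holomorphic for this connection. It defines a holomorphic map from the universal cover of \(X'\) to the ball of positive lines in \(\mathbb C^{1,n}\). This map is equivariant for a representation in \(PU(1,n)\), and its differential is identified with \(d\pi\).

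The modification \(\pi\) induces an isomorphism of fundamental groups and has compact connected fibers. The map is constant on those fibers, and descends to a holomorphic map \(\Phi\) from the universal cover of \(X\) to the ball. The differential of \(\Phi\) is invertible outside codimension two, hence everywhere. The pullback of the Bergman metric descends to the compact manifold \(X\), so it is complete. Thus \(\Phi\) is a covering, and therefore an isomorphism.
\end{proof}

A compact simply connected manifold is not covered by the ball. This excludes the second case of \eqref{eq:cases}.

\section{Semistable bundles with vanishing Chern classes}\label{sec:flat}
\begin{theorem}\label{thm:flat}
Let \(X\) be a simply connected compact Moishezon manifold of dimension \(n\ge2\), with \(\operatorname{Pic}X=\mathbb ZL\) and \(L\) big. Let \(V\) be a holomorphic vector bundle with \(c_1(V)=c_2(V)=0\) in rational cohomology. If no subsheaf of \(V\) has positive degree, then \(V\) is trivial.
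\end{theorem}

The argument of Section~\ref{sec:ball} does not apply, because there may be no ample model for \(L\), and there is no gap as in \eqref{eq:gap}. We proceed in three steps. We first compare the instability of \(V\) for different polarizations (Subsection~\ref{sec:compare}). We then show that it is small on a Fujita approximation of \(L\) (Subsection~\ref{sec:fujita}). Together these make it zero for a fixed ample class (Subsection~\ref{sec:limit}).

Let \(r\) be the rank of \(V\). For ample \(\mathbb Q\)-divisors \(H_1,\dots,H_{n-1}\) on a smooth projective modification \(Y\) of \(X\), put
\[
 I(H_1,\dots,H_{n-1})=\max_{G\subset V_Y}c_1(G)H_1\cdots H_{n-1}.
\]
The maximum is over all coherent subsheaves of the pullback \(V_Y\), including zero.

\subsection{Changing one polarization}\label{sec:compare}
The next lemma is a quantitative form of Bogomolov's instability argument.

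\begin{lemma}\label{lem:compare}
Let \(A,B,H_2,\dots,H_{n-1}\) be ample on \(Y\), and write \((\xi,\eta)=\xi\eta H_2\cdots H_{n-1}\). Then
\[
 I(A,H_2,\dots,H_{n-1})\le\sqrt{2r}\,\frac{(A,B)}{(B,B)}\,I(B,H_2,\dots,H_{n-1}).
\]
\end{lemma}

\begin{proof}
Abbreviate the two values to \(I(A)\) and \(I(B)\). Let \(0=V_0\subset\dots\subset V_s=V_Y\) be the Harder--Narasimhan filtration for \(AH_2\cdots H_{n-1}\). Let \(r_i\) be the rank of \(V_i/V_{i-1}\), and put
\[
 \xi_i=\frac{c_1(V_i/V_{i-1})}{r_i},\qquad \mu_i=(\xi_i,A),\qquad S=\sum_i r_i\mu_i^2 .
\]
Since \(\sum r_i\mu_i=0\),
\begin{equation}\label{eq:IA}
 I(A)=\tfrac12\sum_i r_i|\mu_i|\le\tfrac12\sqrt{rS}.
\end{equation}
We may assume \(S>0\). Apply (C) to each quotient and add. Since \(\operatorname{ch}_2(V)=0\), we get \(\sum r_i(\xi_i,\xi_i)\ge0\).

By the Hodge index theorem, the pairing is negative semidefinite on the orthogonal complement of \(A\). Write \(\eta'\) for the projection of a class \(\eta\) to that complement, and \(|\eta'|^2=-(\eta',\eta')\). The last inequality becomes \(\sum r_i|\xi_i'|^2\le S/(A,A)\). Consider
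\begin{equation}\label{eq:xi}
 \xi=\sum_i r_i\mu_i\xi_i=\sum_{i<s}(\mu_i-\mu_{i+1})c_1(V_i).
\end{equation}
We have \((\xi,A)=S\), and Cauchy--Schwarz gives \(|\xi'|^2\le S^2/(A,A)\). Hence \((\xi,\xi)\ge0\).

Now project \(\xi\) and \(A\) to the orthogonal complement of \(B\). Both classes have nonnegative square, so the projections have lengths at most \(|(\xi,B)|/\sqrt{(B,B)}\) and \((A,B)/\sqrt{(B,B)}\). Therefore
\[
 S=(\xi,A)\le\bigl((\xi,B)+|(\xi,B)|\bigr)\frac{(A,B)}{(B,B)}.
\]
In particular \((\xi,B)>0\). The second expression in \eqref{eq:xi} gives
\[
 (\xi,B)\le(\mu_1-\mu_s)I(B)\le\sqrt{2S}\,I(B).
\]
Thus \(\sqrt S\le2\sqrt2\,I(B)(A,B)/(B,B)\), and \eqref{eq:IA} finishes the proof.
\end{proof}

\subsection{Instability on a Fujita approximation}\label{sec:fujita}
Fix a smooth projective modification \(\pi:X'\to X\). Choose an ample divisor \(A\) on \(X'\) such that \(A-L\) and all the bundles \(\bigwedge^k\pi^*V^*\otimes\OO(A)\) are globally generated. For \(0<\varepsilon<1\), use (D) to choose \(f:Y\to X'\) with
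\[
 L\equiv H+N,\qquad H^n\ge\vol(L)-\varepsilon .
\]
The class \(A-H\) is pseudoeffective. Replacing one nef factor at a time gives
\begin{equation}\label{eq:mixed}
 H^n\le H^{n-i}A^i\le A^n\qquad(0\le i\le n).
\end{equation}
Put \(C=1+2^nA^n\). This constant does not depend on \(\varepsilon\).

The following estimate is modelled on the orthogonality estimate of Boucksom, Demailly, P\u{a}un and Peternell \cite{BDPP}.

\begin{lemma}\label{lem:orth}
Let \(\Theta\) be an effective \(\mathbb Q\)-divisor on a smooth projective modification of \(Y\). If \(\Theta\) is exceptional over \(X\) and \(A-\Theta\) is nef, then \(H^{n-1}\Theta\le C\sqrt\varepsilon\).
\end{lemma}

\begin{proof}
By Hartogs' theorem, adding an effective exceptional divisor to \(L\) does not change its volume. For rational \(0<t\le1\), apply (D) to \(H+t\Theta=(H+tA)-t(A-\Theta)\). This gives
\begin{align*}
 \vol(L)=\vol(L+t\Theta)&\ge(H+tA)^n-nt(H+tA)^{n-1}A+nt(H+tA)^{n-1}\Theta\\
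 &\ge H^n-\sum_{i=2}^n(i-1)\binom ni t^iH^{n-i}A^i+ntH^{n-1}\Theta .
\end{align*}
By \eqref{eq:mixed}, \(ntH^{n-1}\Theta\le\varepsilon+n2^nA^nt^2\). Let \(t\) tend to \(\sqrt\varepsilon\).
\end{proof}

\begin{lemma}\label{lem:small}
Under the hypotheses of Theorem~\ref{thm:flat}, \(I(H,\dots,H)\le C\sqrt\varepsilon\) for all small \(\varepsilon\).
\end{lemma}

\begin{proof}
It suffices to consider a saturated subsheaf \(G\subset V_Y\) of rank \(k>0\). The corresponding saturated subsheaf of \(V\) has degree \(-d\) with \(d\ge0\). Its determinant defines a section
\[
 s\in H^0\bigl(X,\textstyle\bigwedge^kV\otimes L^d\bigr)
\]
with no zeros in codimension one. If \(D\) is the divisorial part of the zero scheme of \(s\) on \(Y\), then \(c_1(G)=-dL+D\).

Pass to a further smooth projective modification on which the ideal of \(s\) is \(\OO(-D')\). The divisor \(D'\) is exceptional over \(X\), and its pushforward to \(Y\) is \(D\). The ideal is a quotient of \(\bigwedge^kV^*\otimes L^{-d}\). By the choice of \(A\), the divisor \((1+d)A-D'\) is globally generated. Lemma~\ref{lem:orth} therefore applies to \(\Theta=D'/(1+d)\). Since \(LH^{n-1}\ge H^n\), we obtain
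\[
 c_1(G)H^{n-1}\le-dH^n+(1+d)C\sqrt\varepsilon .
\]
For small \(\varepsilon\) we have \(C\sqrt\varepsilon\le H^n\). The right side is then at most \(C\sqrt\varepsilon\), for every \(d\ge0\).
\end{proof}

\subsection{Passage to the limit}\label{sec:limit}
\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Take \(\varepsilon\) so small that Lemma~\ref{lem:small} holds and \(H^n\ge\vol(L)/2\). For rational \(0<\delta\le1\), the class \(A_\delta=A+\delta H\) is ample on \(Y\). Use Lemma~\ref{lem:compare} to replace the \(n-1\) copies of \(H\) by \(A_\delta\), one at a time. By \eqref{eq:mixed}, the ratios that occur satisfy
\[
 \frac{A_\delta^{\,i+1}H^{n-1-i}}{A_\delta^{\,i}H^{n-i}}\le\frac{2^{n+1}A^n}{\vol(L)}.
\]
Hence \(I(A_\delta,\dots,A_\delta)\le C'\sqrt\varepsilon\), with \(C'\) independent of \(\delta\) and \(\varepsilon\).

Let \(G\subset\pi^*V\) be saturated, and let \(G_Y\subset V_Y\) be its saturated transform. Then \(f_*c_1(G_Y)=c_1(G)\). Letting \(\delta\to0\) gives \(c_1(G)A^{n-1}\le C'\sqrt\varepsilon\). The left side does not depend on \(\varepsilon\), so it is nonpositive. Thus \(\pi^*V\) is \(A\)-semistable. It is trivial by (A), and so is \(V=\pi_*\pi^*V\).
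\end{proof}

\textbf{A movable class that computes the degree.} The same approximations, taken with \(V=\OO_X\), give movable classes \(f_*(H^{n-1})\) on \(X'\) of \(A\)-degree at most \(A^n\). A subsequence converges as \(\varepsilon\to0\) to a movable class \(\alpha\), and \(L\cdot\alpha\ge\vol(L)>0\). If \(E\) is a \(\pi\)-exceptional prime divisor, then \(A-tE\) is nef for some rational \(t>0\). Lemma~\ref{lem:orth} gives \(E\cdot\alpha=0\).

So the \(\alpha\)-degree of a sheaf on \(X'\) is \(L\cdot\alpha\) times the degree of the corresponding sheaf on \(X\). The statements in (E) consequently hold on \(X\) for our degree.

\section{The destabilizing foliation}\label{sec:foliation}
We return to the manifold of Theorem~\ref{thm:main}. By Section~\ref{sec:ball}, \(K_X=L^{-(n+1)}\) and \(L^n=1\).

\begin{proposition}\label{prop:rc}
Every nonzero torsion-free quotient of \(T_X\) has positive degree, and \(X\) is rationally connected.
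\end{proposition}

\begin{proof}
The bundle \(T_X\) has degree \(n+1\). A quotient of rank \(0<p<n\) and degree \(j\) gives an inclusion \(L^{-j}\subset\Omega_X^p\). The value \(j=0\) contradicts \(h^{p,0}=0\). A negative value contradicts (C) on \(X'\). Now apply (E) to the foliation \(T_X\).
\end{proof}

\begin{theorem}\label{thm:foliation}
If \(X\) is not biholomorphic to \(\CP^n\), then it has an algebraically integrable foliation \(F\), with rationally connected general leaf closure, whose rank \(k\) satisfies
\[
 3\le k\le n-2,\qquad k+1\le\deg F\le n .
\]
\end{theorem}

We construct \(F\) in Subsection~\ref{sec:atiyah} and bound its rank in Subsections~\ref{sec:leaves} and~\ref{sec:pencil}.

\subsection{The Atiyah bundle}\label{sec:atiyah}
Let \(L^\times\) be the complement of the zero section in \(L\). Its \(\mathbb C^*\)-invariant vector fields form a bundle \(\EE\) on \(X\), with a Lie bracket and an exact sequence
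\begin{equation}\label{eq:atiyah}
 0\longrightarrow\OO_X\longrightarrow\EE\xrightarrow{\ \rho\ }T_X\longrightarrow0 .
\end{equation}
For \((\CP^k,\OO(1))\) this is the Euler sequence, with middle term \(\OO(1)^{\oplus(k+1)}\). Put \(V=\EE\otimes L^{-1}\). Its dual is the bundle of first jets of \(L\). Since \(c_1(X)=(n+1)x\) and \(2\operatorname{ch}_2(T_X)=(n+1)x^2\), we have \(c_1(V)=c_2(V)=0\).

\textbf{The semistable case.} Suppose that \(V\) has no subsheaf of positive degree. Then \(V\) is trivial by Theorem~\ref{thm:flat}. The surjection \(V^*\to L\) defines a holomorphic map \(g:X\to\CP^n\) with \(g^*\OO(1)=L\). It has degree \(L^n=1\). Its Jacobian is therefore a nonzero section of \(K_X\otimes L^{n+1}=\OO_X\). So \(g\) is a covering, and hence a biholomorphism.

\textbf{The unstable case.} From now on assume that \(X\) is not biholomorphic to \(\CP^n\). The maximal destabilizing subsheaf \(G\subset\EE\) is then saturated and semistable of slope \(\mu>1\). Its rank \(r\) and degree \(a\) satisfy
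\begin{equation}\label{eq:ar}
 r\le n,\qquad a\ge r+1 .
\end{equation}
The bracket induces an \(\OO_X\)-linear map \(G\otimes G\to\EE/G\). Modulo torsion the source is semistable of slope \(2\mu\), by (E). Every nonzero subsheaf of the target has slope less than \(\mu\). So the map vanishes, and \(G\) is closed under the bracket.

Let \(F\) be the saturation of \(\rho(G)\) in \(T_X\), and let \(k\) be its rank. It is a foliation. It is nonzero, since subsheaves of \(\OO_X\) have nonpositive degree. The kernel of \(\rho|_G\) is either zero or \(\OO_X\), so
\[
 r\in\{k,k+1\},\qquad \deg F\ge a\ge k+1 .
\]
Every nonzero torsion-free quotient of \(F\) receives a generically surjective map from \(G\), and so has slope at least \(\mu\). By (E), the leaves are algebraic and a general leaf has rationally connected closure.

Suppose that \(k=n\). Then \(G\to T_X\) is an injection of reflexive sheaves of the same rank, with \(\deg G\ge\deg T_X\). It is therefore an isomorphism, and \eqref{eq:atiyah} splits. A splitting is a holomorphic connection on \(L\). Its curvature vanishes because \(h^{2,0}=0\), contrary to \(c_1(L)\ne0\). Thus \(k<n\). Proposition~\ref{prop:rc}, applied to \(T_X/F\), gives \(\deg F\le n\).

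\subsection{Leaves of dimension one or two}\label{sec:leaves}
We use the adjunction argument for leaves from \cite{ADK,AD}, applied on \(L^\times\). Let \(\overline Z\) be the closure of a general leaf and \(Z\) its normalization. The pullback \(L_Z\) is big, because \(\overline Z\) passes through a general point. On the smooth locus of \(Z\), let \(\EE_Z\) be the bundle \eqref{eq:atiyah} associated with \(L_Z\).

The inclusion \(\det G=L^a\subset\bigwedge^r\EE\) gives an invariant homomorphism from \(\Omega^r_{L^\times}\) to the pullback of \(L^{-a}\). Restrict it to the preimage of \(\overline Z\). At a general point of this preimage, the vector fields in \(G\) are tangent to it. Since the target is torsion-free, the restriction factors through the \(r\)-forms of the preimage. By (F) it extends to the normalization \(L_Z^\times\). We obtain
\begin{equation}\label{eq:section}
 H^0\bigl(Z_{\rm reg},\textstyle\bigwedge^r\EE_Z\otimes L_Z^{-a}\bigr)\ne0 .
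\end{equation}
If \(r=k\), this section has nonzero image in \(\bigwedge^kT_Z\otimes L_Z^{-a}\), because \(G\to F\) is generically an isomorphism. If \(r=k+1\), then \(\bigwedge^r\EE_Z=\bigwedge^kT_Z\). In either case
\begin{equation}\label{eq:adjunction}
 -K_Z\sim aL_Z+\Delta,\qquad \Delta\ge0 .
\end{equation}

If \(k=1\), then \(a\ge2\). Taking degrees in \eqref{eq:adjunction} gives \(Z=\CP^1\), \(L_Z=\OO(1)\) and \(a=2\).

If \(k=2\), then \(a\ge3\). The minimal resolution \(Z'\to Z\) is a smooth Moishezon surface, hence projective. Write \(-K_{Z'}\sim aL_Z+\Delta'\), with \(\Delta'\) pushing forward to \(\Delta\). Minimality makes \(-\Delta'\) nef on the exceptional curves, so \(\Delta'\ge0\) by the negativity lemma. Thus \(-K_{Z'}\) is big, and \(Z'\) is either \(\CP^2\) or fibered by rational curves. A general fiber \(\ell\) would satisfy
\[
 2=-K_{Z'}\cdot\ell\ge a\,L_Z\cdot\ell\ge3,
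\]
which is absurd. Hence \(Z=Z'=\CP^2\), \(L_Z=\OO(1)\) and \(a=3\).

In both cases \(a=k+1\), so \(r=k\) by \eqref{eq:ar}. The bundle in \eqref{eq:section} is then \(\OO(-1)^{\oplus(k+1)}\), which has no nonzero sections. This contradiction proves \(k\ge3\). For larger \(k\) a normal Moishezon variety need not have a projective model with this property of the minimal resolution, and our argument stops.

\subsection{Foliations of codimension one}\label{sec:pencil}
Suppose that \(k=n-1\). Then \(j=\deg(T_X/F)\le1\). The general leaves are the general fibers of a meromorphic map \(f\) to a smooth curve, and this curve is \(\CP^1\) because \(h^{1,0}=0\). Write \(f=s_0/s_1\), where \(s_0,s_1\in H^0(X,L^d)\) have no common divisor. The set \(U=X\setminus\{s_0=s_1=0\}\) is simply connected.

\textbf{Each fiber has one component.} Let \(D_1,D_2\) be distinct components of one fiber, of degrees \(d_1,d_2>0\). Choose a meromorphic function \(u\) with divisor \(d_2D_1-d_1D_2\). Both components are invariant under \(F\), so \(du/u\) restricts to a holomorphic map \(F\to\OO_X\). This map is zero, because the nonzero torsion-free quotients of \(F\) have positive degree. Hence \(u\) is a rational function of \(f\). Such a function cannot have a zero divisor and a polar divisor in the same fiber.

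\textbf{At most two fibers are multiple.} Suppose that three fibers have multiplicities \(m_1,m_2,m_3\ge2\). The triangle group with these orders has a nontrivial finite quotient. It defines a connected cover of \(\CP^1\) of degree greater than one, branched only over the three points, with ramification orders dividing the \(m_i\). The normalized pullback to \(U\) is unramified. It is connected because the general fiber of \(f\) is irreducible. This contradicts \(\pi_1(U)=1\).

Choose two fibers \(m_1D_1\) and \(m_2D_2\), with \(m_i\ge1\), that include all the multiple ones. The form \(s_1ds_0-s_0ds_1\) defines \(F\) and takes values in \(L^{2d}\). Its zero divisor is \((m_1-1)D_1+(m_2-1)D_2\). Since \(d=m_i\deg D_i\), we get
\[
 j=2d-\sum_{i=1}^2(m_i-1)\deg D_i=\deg D_1+\deg D_2\ge2 .
\]
This contradiction proves \(k\le n-2\), and completes the proof of Theorem~\ref{thm:foliation}.

\subsection{The equivalent conditions}
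\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertions follow from Subsection~\ref{sec:generator}, Theorem~\ref{thm:ball} and Proposition~\ref{prop:rc}. Standard projective space satisfies (ii)--(v), with (iii) given by Bott's formula. Suppose that (i) fails, and take \(G\) and \(F\) as in Subsection~\ref{sec:atiyah}. We show that each of the other conditions fails.

The slope of \(F\) is at least \(1+1/k>1+1/n\), so (ii) fails.

Put \(p=n-k\) and \(j=n+1-\deg F\). Theorem~\ref{thm:foliation} gives \(2\le p\le n-3\) and \(1\le j\le p\). The determinant of the conormal sheaf of \(F\) gives a nonzero section of \(\Omega_X^p\otimes L^j\). So (iii) fails.

A curve as in (iv) has \(L\)-degree one and is free. The sheaf \(G\) is a subbundle of \(\EE\) outside a set of codimension at least two. A general small deformation \(\ell\) of the curve avoids that set and has the same normal bundle. The restriction \(\EE|_\ell\) is an extension of this normal bundle by \(\EE_\ell=\OO(1)^{\oplus2}\), so it equals \(\OO(1)^{\oplus(n+1)}\). Its subbundle \(G|_\ell\) then has degree \(a\le r\), contrary to \eqref{eq:ar}. So (iv) fails.

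Finally, the first jet of a section of \(L\) is a homomorphism \(V\to\OO_X\). It vanishes on \(G\otimes L^{-1}\), which is semistable of positive slope. If \(|L|\) has image of dimension \(q\), these jets span a subspace of dimension \(q+1\) in the general fiber of \(V^*\). Hence \(3\le k\le r\le n-q\), and (v) fails.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Alpoge} L.~Alp\"oge, \emph{A compact complex threefold fibred by tori over the projective line, and the six-sphere}, manuscript, 2026.
\bibitem{AD} C.~Araujo and S.~Druel, On Fano foliations, \emph{Adv. Math.} 238 (2013).
\bibitem{ADK} C.~Araujo, S.~Druel and S.~Kov\'acs, Cohomological characterizations of projective spaces and hyperquadrics, \emph{Invent. Math.} 174 (2008).
\bibitem{Artin} M.~Artin, Algebraization of formal moduli II, \emph{Ann. of Math.} 91 (1970).
\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010).
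\bibitem{Bog} F.~Bogomolov, Holomorphic tensors and vector bundles on projective varieties, \emph{Math. USSR Izv.} 13 (1979).
\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, \emph{J. Algebraic Geom.} 22 (2013).
\bibitem{CP} F.~Campana and M.~P\u{a}un, Foliations with positive slopes and birational stability of orbifold cotangent bundles, \emph{Publ. Math. IH\'ES} 129 (2019).
\bibitem{Engel} P.~Engel, Complex structures on \(S^6\), arXiv:2609.38442.
\bibitem{GKP16} D.~Greb, S.~Kebekus and T.~Peternell, Movable curves and semistable sheaves, \emph{Int. Math. Res. Not.} (2016).
\bibitem{GKP22} D.~Greb, S.~Kebekus and T.~Peternell, Projective flatness over klt spaces and uniformisation of varieties with nef anti-canonical divisor, arXiv:2006.08769.
\bibitem{Gue} H.~Guenancia, Semistability of the tangent sheaf of singular varieties, \emph{Algebr. Geom.} 3 (2016).
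\bibitem{HK} F.~Hirzebruch and K.~Kodaira, On the complex projective spaces, \emph{J. Math. Pures Appl.} 36 (1957).
\bibitem{IJZ} M.~Iwai, S.~Jinnouchi and S.~Zhang, The Miyaoka--Yau inequality for singular varieties with big canonical or anticanonical divisors, arXiv:2507.08522.
\bibitem{Jin} S.~Jinnouchi, The Kobayashi--Hitchin correspondence for nef and big classes, arXiv:2603.10312.
\bibitem{Kollar} J.~Koll\'ar, Flips, flops, minimal models, etc., \emph{Surveys in Differential Geometry} 1 (1991).
\bibitem{Langer} A.~Langer, Semistable sheaves in positive characteristic, \emph{Ann. of Math.} 159 (2004).
\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.
\bibitem{LXX} K.~Liu, W.~Xia and H.~Xu, Exotic complex structure on \(\CP^6\), arXiv:2611.38819.
\bibitem{Nak87} I.~Nakamura, Moishezon threefolds homeomorphic to \(\mathbb P^3\), \emph{J. Math. Soc. Japan} 39 (1987).
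\bibitem{Nak91} I.~Nakamura, A subadjunction formula and Moishezon fourfolds homeomorphic to \(\mathbb P^4_{\mathbb C}\), \emph{Proc. Japan Acad. Ser. A} 67 (1991).
\bibitem{Pet} T.~Peternell, A rigidity theorem for \(\mathbb P_3(\mathbb C)\), \emph{Manuscripta Math.} 50 (1985).
\bibitem{Sim88} C.~Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, \emph{J. Amer. Math. Soc.} 1 (1988).
\bibitem{Sim92} C.~Simpson, Higgs bundles and local systems, \emph{Publ. Math. IH\'ES} 75 (1992).
\bibitem{Siu} Y.-T.~Siu, Nondeformability of the complex projective space, \emph{J. Reine Angew. Math.} 399 (1989); errata, 431 (1992).
\bibitem{Tian} G.~Tian, On stability of the tangent bundles of Fano varieties, \emph{Internat. J. Math.} 3 (1992).
\bibitem{Yau} S.-T.~Yau, Calabi's conjecture and some new results in algebraic geometry, \emph{Proc. Natl. Acad. Sci. USA} 74 (1977).
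\end{thebibliography}
\end{document}
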